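\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cpone}{\C\textup{P}^1}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Int}{Int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Recognizing Milnor fibers among Stein fillings is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm can decide whether a Stein filling of the link of a rational surface singularity is a Milnor fiber, up to symplectic deformation. This happens for one fixed sandwiched singularity of multiplicity seven, and for fillings that are simply connected and known in advance to be homeomorphic to a Milnor fiber. It follows that the classification of simply connected Stein surfaces up to deformation is undecidable. The main geometric ingredient is a Torelli-type theorem: for a rational singularity with reduced fundamental cycle, the disk arrangement that generates a filling can be recovered from the abstract symplectic manifold, with no identification of its boundary. We then encode a word problem in the monodromy of an arrangement of six disks.
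\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the problem of telling which Stein fillings of a singularity link come from algebraic geometry. The link $Y$ of a normal surface singularity $(X,0)$ has a canonical contact structure $\xi$, and the Milnor fiber of any smoothing is a Stein filling of $(Y,\xi)$. For quotient singularities, every minimal symplectic filling is diffeomorphic to a Milnor fiber \cite{Li,NPP1,PPSU}. In general there are other fillings \cite{BNP}, and one would like to have a criterion that singles out the Milnor fibers.

Sandwiched singularities are the natural place to look for such a criterion, because both sides of the comparison have explicit descriptions. De Jong and van Straten \cite{DJVS} obtain all Milnor fibers from \emph{picture deformations} of a decorated plane curve germ. Plamenevskaya and Starkston \cite{PS1,PS2} obtain all minimal fillings by applying the same construction to more general arrangements of disks, called DJVS arrangements. An arrangement is specified by a finite amount of data, namely a braided wiring diagram or a monodromy factorization. Using incidence matrices, they find \emph{unexpected} fillings that are not homeomorphic to any Milnor fiber; see also \cite{NPP2}. They point out two obstacles to going further. It is hard to tell whether an arrangement is isotopic to a picture deformation, and different arrangements might give the same Stein manifold. The paper \cite{PS2} ends by asking for more general criteria of nonrealizability.

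We prove that a complete effective criterion does not exist. Throughout, deformation equivalences are allowed to act arbitrarily on the boundary.

\begin{theorem}\label{thm:main}
There exist a sandwiched singularity of multiplicity $7$ with contact link $(Y,\xi)$, a simply connected Milnor fiber $W$ of this singularity, and a computable sequence of DJVS arrangements whose Stein fillings $W_1,W_2,\dots$ of $(Y,\xi)$ have the following properties.

\textup{(1)} Each $W_j$ is homeomorphic to $W$, by a homeomorphism that is the identity on $Y$ and preserves the first Chern class.

\textup{(2)} Either $W_j$ is Stein deformation equivalent to $W$, or $W_j$ is not symplectically deformation equivalent to any Milnor fiber of any singularity with link $Y$.

\textup{(3)} There is no algorithm that determines, given $j$, which of these two cases occurs.

\noindent Moreover, $(Y,\xi)$ has infinitely many Stein fillings that satisfy \textup{(1)} and are pairwise not symplectically deformation equivalent.
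\end{theorem}

The theorem has a consequence that does not mention singularities. Markov \cite{Ma} used the fundamental group to show that $4$-manifolds cannot be classified algorithmically. In high dimensions, Seidel \cite{Se1} and McLean \cite{McL} proved analogous results for symplectic structures on topologically simple manifolds, by hiding a group in symplectic cohomology. We are not aware of an earlier result of this kind for simply connected manifolds of dimension four.

\begin{cor}\label{cor:markov}
There is no algorithm that decides whether two simply connected Stein domains of real dimension four, presented as Lefschetz fibrations, are Stein deformation equivalent. The same holds for symplectic deformation equivalence and for symplectomorphism of the completions. All three problems remain undecidable when one of the domains is fixed, and the other is assumed to be homeomorphic to it and to have the same contact boundary.
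\end{cor}

Planar contact manifolds with infinitely many Stein fillings were recently found by Baykur \cite{Ba} and Ozbagci \cite{Oz}; their fillings are pairwise non-homeomorphic. No topological invariant can separate the fillings in Theorem~\ref{thm:main}, and we do not know whether they are all diffeomorphic (see Remark~\ref{rmk:smooth}). To distinguish them, we remove the second obstacle mentioned above, for all rational singularities with reduced fundamental cycle. The link of such a singularity has a standard planar open book. A DJVS arrangement amounts to a positive factorization $\F$ of its monodromy, and we write $W_\F$ for the corresponding filling.

\begin{theorem}\label{thm:torelli}
Let $\F$ and $\F'$ be positive factorizations of the monodromy of the standard open book of a rational singularity with reduced fundamental cycle. The following are equivalent:

\textup{(a)} $\F$ and $\F'$ are related by Hurwitz moves and an orientation-preserving diffeomorphism of the page;

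\textup{(b)} $W_\F$ and $W_{\F'}$ are Stein deformation equivalent;

\textup{(c)} the completions of $W_\F$ and $W_{\F'}$ are symplectomorphic;

\textup{(d)} $W_\F$ and $W_{\F'}$ are symplectically deformation equivalent.
\end{theorem}

The correspondence between fillings and factorizations is due to Wendl \cite{We1}, and it is stated as a bijection in \cite{LVW2} and \cite[Theorem 4.2]{PS2}. It is constructed from holomorphic curves asymptotic to the binding of a fixed open book. What we need, and prove in Theorem~\ref{thm:torelli}, is that an abstract equivalence respects the factorization even though it may not respect the open book. This fails for general planar open books (Remark~\ref{rmk:false}). Our proof follows the method of McDuff \cite{McD} and Lisca \cite{Li}, but it studies holomorphic spheres in an auxiliary closed manifold in which the filling has been replaced by the resolution.

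The undecidability comes from Mihailova's fiber products in a product of two free groups \cite{Mi}. Liberman and Teicher \cite{LT} used subgroups of this product to show that Hurwitz equivalence is undecidable for factorizations into arbitrary braids. Here all factors must be Dehn twists, their product must be the monodromy of a singularity, and half of the dichotomy must produce a picture deformation. We achieve this with arrangements made of two triples of disks, in which every double point of the first triple is pinned to a double point of the second. The arrangements are varied by partial conjugation, as in \cite{ADK,Au}.

Section~\ref{sec:setup} recalls the description of fillings and Milnor fibers by factorizations. Theorem~\ref{thm:torelli} is proved in Section~\ref{sec:torelli}. In Section~\ref{sec:blocks} we build a polynomial arrangement whose monodromy splits into two blocks with controlled monodromy groups. In Section~\ref{sec:distinguish} we conjugate these blocks and prove Theorem~\ref{thm:main}.

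\section{Picture deformations and monodromy factorizations}\label{sec:setup}

\subsection{Planar open books and their fillings}
Let $G$ be the minimal resolution graph of a rational singularity with reduced fundamental cycle. It is a tree of spheres $E_v$ with $E_v\cdot E_v=-b_v$, where $b_v\geq 2$ and $b_v$ is at least the valency $a_v$ of $v$. We write $s$ for the number of vertices, and we also write $G$ for the configuration $\bigcup E_v$. The multiplicity of the singularity is
$$
m=\sum_v (b_v-a_v).
$$
For each vertex take a sphere $P_v$ with $b_v$ holes, and for each edge glue the two corresponding surfaces along a boundary circle. This gives a planar surface $P$ with $m$ boundary components. Let $\F_G$ be the collection of all the gluing circles and all the boundary circles, and let $\phi$ be the product of the positive Dehn twists about them. The \emph{standard open book} $(P,\phi)$ supports the contact link $(Y,\xi)$; see \cite{GM,PaS} and \cite[Section 4]{PS1}.

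A \emph{factorization} is a sequence $\F$ of homotopically nontrivial simple closed curves in $P$ such that the product of the positive Dehn twists about them is $\phi$. Two factorizations are \emph{equivalent} if they are related as in Theorem~\ref{thm:torelli}(a); the diffeomorphism may permute the boundary components. The total space $W_\F$ of the Lefschetz fibration with vanishing cycles $\F$ is a Stein filling of $(Y,\xi)$, and its Stein structure is determined by the fibration up to Stein homotopy \cite{LVW1}. Every minimal filling is deformation equivalent to some $W_\F$ \cite{We1}. Factorizations and braided wiring diagrams of DJVS arrangements can be converted into each other by the procedure of \cite[Section 4]{PS2}.

Two fillings are \emph{symplectically deformation equivalent} if, after a diffeomorphism, their symplectic forms are joined by a path of symplectic forms with convex boundary.

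\subsection{Algebraic factorizations}\label{ss:algebraic}
Our examples will use the following graphs. Given positive integers $\alpha=(\alpha_0,\dots,\alpha_6)$, let $G(\alpha)$ be the star-shaped graph with central vertex $-7$ and seven legs, where the $i$-th leg is a chain of $\alpha_i-1$ vertices of self-intersection $-2$. Then $P$ is a disk with six holes, and $\phi=\prod\tau_i^{\alpha_i}$, where $\tau_0$ is the twist about the outer boundary and $\tau_1,\dots,\tau_6$ are the twists about the holes.

Put $k=\alpha_0$. In de Jong--van Straten's theory, the singularities with graph $G(\alpha)$ are encoded by germs of six smooth branches $y=f_i(x)$ such that each difference $f_i-f_j$ vanishes to order exactly $k$, with weights $w_i=k+\alpha_i$. A \emph{picture deformation} is a holomorphic family $y=f_i(x,t)$ whose branches meet transversely for small $t\ne0$, together with marked points. These include all the intersection points, and $w_i$ of them lie on the $i$-th branch. The monodromy of the projection to the $x$-axis gives a factorization. It has one curve for each marked point, enclosing the holes of the branches through that point. We call such factorizations \emph{algebraic}.

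\begin{theorem}[{\cite{DJVS}, \cite[Theorems 1.3 and 1.4]{PS1}}]\label{thm:djvs}
Up to Stein deformation equivalence, the Milnor fibers of the singularities with graph $G(\alpha)$ are exactly the fillings $W_\F$ with $\F$ algebraic.
\end{theorem}

If $y_1,\dots,y_6$ are polynomials of degree $k$ with distinct leading coefficients whose graphs meet transversely, then $y=t^k y_i(x/t)$ is a picture deformation. Hence the factorization of such a polynomial arrangement becomes algebraic, for a suitable $\alpha$, once we add at least one boundary-parallel curve around each hole. The added curves correspond to free marked points.

\begin{lemma}\label{lem:finite}
For fixed $\alpha$, there are finitely many algebraic factorizations up to equivalence.
\end{lemma}

\begin{proof}
Given a picture deformation, let $\delta=\prod_{i<j}(f_i-f_j)$. For $t=0$ this function vanishes to order $15k$. By Weierstrass division, $f_i=g_i+x\delta h_i$, where $g_i$ is a polynomial in $x$ of degree at most $15k$. For $\lambda\in[0,1]$, the difference of the functions $f_i-\lambda x\delta h_i$ and $f_j-\lambda x\delta h_j$ is
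$$
(f_i-f_j)\Big(1-\lambda x\,\frac{\delta}{f_i-f_j}\,(h_i-h_j)\Big).
$$
The second factor has no zeros on a small bidisk that does not depend on $\lambda$. So, over a small disk, the arrangement is isotopic to that of the $g_i$ through arrangements with the same incidences.

After rescaling $x$, we obtain six polynomials of degree at most $15k$ such that each difference has exactly $k$ zeros in the closed unit disk, all simple and interior. There are finitely many possible incidence matrices. The sextuples with a given incidence matrix form a semialgebraic set, which has finitely many connected components. The equivalence class of the factorization is constant on each component, since the number of free marked points on each branch is determined by the weights.
\end{proof}

\begin{lemma}\label{lem:homeo}
Let $\F,\F'$ be factorizations for $G(\alpha)$ of the same length whose corresponding curves enclose the same holes. Suppose that they contain a boundary-parallel curve around each hole. Then $W_\F$ and $W_{\F'}$ are simply connected, and there is a homeomorphism between them that is the identity on $Y$ and preserves $c_1$.
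\end{lemma}

\begin{proof}
The boundary-parallel vanishing cycles kill $\pi_1(P)$, so the fillings are simply connected. The filling $W_\F$ is the complement of a neighborhood of six disks in a blown-up ball, with one exceptional sphere for each of the $n$ curves of $\F$. Thus $H_2(W_\F)$ is the kernel of the incidence matrix $\Z^n\to\Z^6$, with the standard negative definite form, and $c_1$ evaluates as the sum of the coordinates; compare \cite[Section 6]{PS1}. The exceptional spheres meet $W_\F$ in planar surfaces. Up to sign, these represent the coordinate functionals, which generate $H_2(W_\F,Y)=H_2(W_\F)^*$. The boundary of each of them is homologous to the sum of the binding components of the holes enclosed by the corresponding curve.

The intersection form, the class $c_1$ and the map $H_2(W_\F,Y)\to H_1(Y)$ are therefore determined by the incidence matrix. We get an isometry $H_2(W_\F)\to H_2(W_{\F'})$ that preserves $c_1$ and induces the identity on $H_1(Y)$. By Boyer's theorem \cite[Theorem 0.7 and Proposition 0.8]{Bo}, for simply connected smooth $4$-manifolds bounded by a rational homology sphere, such an isometry is induced by a homeomorphism extending the identity of the boundary.
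\end{proof}

\subsection{Central blocks}
Shrinking the six holes to punctures maps the mapping class group of $P$ onto the pure braid group $PB_6$. The kernel is generated by the central twists $\tau_1,\dots,\tau_6$, so $PB_6$ acts on curves in $P$. For a sequence of curves $\B$, let $H(\B)\subset PB_6$ be the \emph{monodromy group} generated by the corresponding twists. It is unchanged by Hurwitz moves. We call $\B$ a \emph{central block} if the product of its twists is a product of boundary twists. In this case $g\B$ is a central block with the same product, for every $g\in PB_6$. The following observation is well known; see \cite{Au}.

\begin{lemma}\label{lem:central}
A central block $\B$ can be moved to any position in a sequence by Hurwitz moves, without changing any curves. If $\E$ is any sequence and $g\in H(\E)$, then $\E\cdot\B$ is Hurwitz equivalent to $\E\cdot g\B$.
\end{lemma}

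\begin{proof}
There are two ways to move a curve $c$ across $\B$. The first leaves $\B$ unchanged and applies its product, or the inverse, to $c$; this fixes $c$. The second leaves $c$ unchanged and applies $\tau_c^{\pm1}$ to $\B$, with a sign that depends on the direction. Moving $c$ across in one way and back in the other replaces $\B$ by $\tau_c^{\pm1}\B$.
\end{proof}

\section{Recovering the factorization from the filling}\label{sec:torelli}

In this section $G$ is the graph of an arbitrary rational singularity with reduced fundamental cycle.

\subsection{Pointed rulings}

\begin{definition}
A \emph{pointed ruling} on a closed connected symplectic $4$-manifold $(M,\omega)$ consists of a submanifold $M_\infty\cong D^2\times S^2$ with symplectic fibers $\{pt\}\times S^2$, and disjoint symplectic disks $\sigma_1,\dots,\sigma_m$. Each disk is required to meet $M_\infty$ in a section over a collar of $\partial D^2$ that is $\omega$-orthogonal to the fibers. A tame almost complex structure $J$ is \emph{adapted} if these fibers and disks are $J$-holomorphic.
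\end{definition}

Let $F\in H_2(M)$ be the fiber class. The intersection number of $\sigma_i$ with a closed surface in $M\setminus M_\infty$ depends only on the class of the surface in $H_2(M)$, and $F\cdot\sigma_i=1$. By an \emph{$F$-curve} we mean a connected union of $J$-holomorphic spheres, with positive multiplicities, in the class $F$. We use the following standard consequences of McDuff's theorem \cite{McD}, Gromov compactness, and positivity of intersections; see \cite[Chapters 6 and 7]{We2}.

(R1) The manifold $M$ is a blow-up of a ruled surface with fiber class $F$. The lattice $F^\perp$ is negative semidefinite with radical $\Z F$, and it is spanned by $F$ and classes of exceptional spheres. For every adapted $J$, each exceptional class is represented by a union of $J$-holomorphic spheres, and every point lies on an $F$-curve.

(R2) A closed irreducible $J$-curve $C$ has $F\cdot C\ge0$. If $F\cdot C=0$ and $C$ meets an $F$-curve, then $C$ is one of its components. In particular, the supports of two $F$-curves are equal or disjoint. An irreducible $F$-curve is an embedded sphere, and nearby $F$-curves foliate a neighborhood of it. The components of a reducible $F$-curve have negative square.

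(R3) If $J$ is generic on an open set, then every simple $J$-sphere meeting this set has $c_1\geq1$. By adjunction, such a sphere is an exceptional sphere whenever its square is negative.

(R4) Call an adapted $J$ \emph{regular} if each reducible $F$-curve is a union of two exceptional spheres. Since $c_1(F)=2$, this holds if $J$ is generic on an open set that meets all components of all reducible $F$-curves. For regular $J$, the $F$-curves are the fibers of a Lefschetz fibration. Any two regular structures are joined by a path of regular structures, since spheres with $c_1\le0$ occur in codimension at least two. The same is true when $\omega$ varies in a family that preserves the pointed ruling.

For regular $J$, the disks $\sigma_i$ are sections of the fibration on $M\setminus \Int M_\infty$, whose base is therefore a disk. The vanishing cycles are curves in a sphere with $m$ punctures. We write $\F(M)$ for their equivalence class under Hurwitz moves and orientation-preserving diffeomorphisms. By (R4), it is independent of $J$ and invariant under deformation.

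\subsection{The cap construction}
Let $\F$ be a factorization. Up to Liouville homotopy, $W_\F$ is obtained by rounding the corners of an exact symplectic Lefschetz fibration over the disk which is a symplectic product near its horizontal boundary \cite{Se2,LVW1}. Fill the $m$ holes of every fiber by disks; their centers give symplectic sections $\sigma_i$. Since area-preserving diffeomorphisms of $S^2$ are Hamiltonian, the fibration extends symplectically over a second disk, without new singular fibers. We obtain a closed manifold
$$
M_\F=W_\F\cup C
$$
with a pointed ruling contained in the \emph{cap} $C$. There is an adapted $J$ for which all the fibers are holomorphic, so $\F(M_\F)$ is the class of $\F$.

As a smooth manifold, $C$ can be taken to be the same for all factorizations. It is built from $Y\times I$ by attaching $m$ two-handles, with cocores $\sigma_i$, and a copy of $D^2\times S^2$. In particular $\chi(C)=m+2$, and the complement of $M_\infty\cup\bigcup\sigma_i$ in $C$ retracts to $Y$.

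\begin{lemma}\label{lem:noclass}
There is no class $e\in H_2(C)$ with $e\cdot F=0$ and $e\cdot e=-1$.
\end{lemma}

\begin{proof}
We regard $C$ as a subset of $M_{\F_G}$. For each curve $c$ of $\F_G$, let $e_c$ be a component of the corresponding singular fiber. The classes $e_c$ are pairwise orthogonal, have square $-1$, and span $F^\perp$ together with $F$. Thus $e=\pm e_c+nF$ for some $c$ and $n$. Choose $v$ with $c\subset\partial P_v$. The union of $P_v$ and the thimbles of its boundary circles is a sphere in $W_{\F_G}$. It has intersection number $\pm1$ with $e_c$ and $0$ with $F$. This is impossible, because it is disjoint from $C$.
\end{proof}

\begin{definition}
Let $W$ be a Liouville domain whose boundary is contactomorphic to $(Y,\xi)$. A \emph{closure} of $W$ is a closed symplectic manifold $M=W^+\cup C$, where $C$ is one of the caps above with its pointed ruling and a constant multiple of its symplectic form, together with a symplectic embedding $W\to W^+$ that is a homotopy equivalence.
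\end{definition}

\begin{prop}\label{prop:closure}
If $M$ and $M'$ are closures of the same Liouville domain $W$, then $\F(M)=\F(M')$.
\end{prop}

The rest of this section is mostly devoted to the proof.

\subsection{Replacing the filling by the resolution}
By Gay and Stipsicz \cite{GS}, there is a compact symplectic neighborhood $N$ of the configuration $G$, in which the spheres $E_v$ are symplectic and meet orthogonally, with the following property. There is a Liouville vector field on $N\setminus G$ that is outward transverse to the boundaries of a family of neighborhoods $N_\epsilon$, $0<\epsilon\le1$, which shrink from $N_1=N$ to $G$ and whose boundaries foliate $N\setminus G$. The contact boundary of $N$ is $(Y,\xi)$ \cite{GM,PaS}.

The Liouville flow embeds $N\setminus G$ into the symplectization of $Y$. Fix a contactomorphism $Y\to\partial W$. The domain $W$ contains the negative half of the symplectization, so after scaling down the form on $N$ we can regard $N\setminus G$ as a subset of $W$. Let $W_\epsilon\subset W$ be the subdomain bounded by $\partial N_\epsilon$. Define
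$$
Z=(M\setminus W_1)\cup N,\qquad Z'=(M'\setminus W_1)\cup N.
$$
These are closed symplectic manifolds with pointed rulings. For every $\epsilon$ we recover $M$ from $Z$, and $M'$ from $Z'$, by replacing $N_\epsilon$ with $W_\epsilon$.

Since $W\to W^+$ is a homology isomorphism, the region between $N$ and $C$ has the homology of a product. It follows that $H_1(Z)=0$ and $\chi(Z)=(s+1)+(m+2)$, so that $F^\perp\subset H_2(Z)$ has rank $s+m$. It also follows that $H_2(Z\setminus G)=H_2(C)$, and that the second homology of the complement of $M_\infty\cup\bigcup\sigma_i$ in $Z$ is spanned by the spheres $E_v$.

\begin{lemma}\label{lem:fiber}
There are disjoint exceptional spheres $e_1,\dots,e_m\subset Z\setminus M_\infty$ with the following properties.

\textup{(i)} Each $e_j$ meets $G$ in one point, and $b_v-a_v$ of the spheres meet $E_v$.

\textup{(ii)} Each $e_j$ meets $\bigcup\sigma_i$ in one point, and each disk $\sigma_i$ meets one of the spheres.

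\textup{(iii)} These intersections are transverse and positive, and $\sum E_v+\sum e_j=F$. The classes $E_v$, $e_j$ form a basis of $F^\perp\otimes\Q$.
\end{lemma}

\begin{proof}
Choose an adapted $J$ that makes $G$ holomorphic and is generic away from $G\cup M_\infty\cup\bigcup\sigma_i$. Let $D$ be an $F$-curve through a point of $G$. Since $G$ is connected and $F\cdot E_v=0$, the curve $D$ contains $G$ by (R2). Its other components $e_1,\dots,e_\ell$ are exceptional spheres by (R3). They are disjoint. Indeed, if $e_i$ met $e_j$, then $(e_i+e_j)^2\geq0$, so $e_i+e_j$ would be a multiple of $F$. It would then meet no other component of the connected curve $D$.

An $F$-curve disjoint from $D$ is irreducible, since otherwise its components would be exceptional spheres in $Z\setminus G$, contrary to Lemma~\ref{lem:noclass}. By (R1) and (R2), $F^\perp$ is spanned by components of $F$-curves. So it is spanned by the components of $D$, and $\ell\geq m$.

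Write $D=\sum\mu_vE_v+\sum n_je_j$ and $x_{jv}=e_j\cdot E_v\ge 0$. Each $e_j$ meets $G$. The equations $D\cdot e_j=0$ and $D\cdot E_v=0$ read
$$
n_j=\sum_v x_{jv}\mu_v,\qquad \sum_j n_jx_{jv}=b_v\mu_v-\sum_{u\text{ adjacent to }v}\mu_u.
$$
Divide the second equation by $\mu_v$ and sum over $v$. By the Cauchy--Schwarz inequality,
$$
\ell\le\sum_j\Big(\sum_v x_{jv}\Big)^2\le\sum_j\Big(\sum_v x_{jv}\mu_v\Big)\Big(\sum_v \frac{x_{jv}}{\mu_v}\Big)
=\sum_v b_v-\sum_{\text{edges }uv}\Big(\frac{\mu_u}{\mu_v}+\frac{\mu_v}{\mu_u}\Big)\le m.
$$
Equality must hold throughout. Thus $\ell=m$, each $e_j$ meets $G$ once, and all the multiplicities are equal. They are equal to $1$ because $F\cdot\sigma_i=1$. This gives (i) and the homological claims in (iii).

Each $\sigma_i$ is disjoint from $G$, so it meets exactly one sphere $e_j$, in one transverse point. If some $e_j$ missed all the disks, its class would lie in the span of the $E_v$, contrary to (iii). This proves (ii).
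\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closure}]
Let $e_j\subset Z$ and $e_j'\subset Z'$ be given by Lemma~\ref{lem:fiber}, and denote the disks in $Z'$ by $\sigma_j'$. We will find a region that contains all the singular fibers and is common to $M$ and $M'$.

\emph{Step 1: matching the spheres.} Fix $m$ disjoint small symplectic disks in $N$ orthogonal to $G$, with $b_v-a_v$ of them meeting $E_v$. A Hamiltonian isotopy supported in $N$ and preserving $G$ moves the points $e_j\cap G$ to the centers of these disks. After a local modification, $e_j$ agrees with one of the fixed disks near $G$. To see this, take Darboux coordinates in which $E_v$ is $\{z_2=0\}$ and the fixed disk is $\{z_1=0\}$. After a $C^1$-small perturbation, $e_j$ is the graph $z_1=Az_2$ of a real linear map with $\det A>-1$. Multiplying by a cutoff function that varies slowly with $\log|z_2|$ keeps the graph symplectic. In the same way, we make $e_j$ orthogonal to the disk $\sigma_i$ that it meets.

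We do the same in $Z'$, and number everything so that $e_j$ and $e_j'$ agree near $G$, $e_j$ meets $\sigma_j$, and $e_j'$ meets $\sigma'_j$. Put $D=G\cup\bigcup e_j$ and $D'=G\cup\bigcup e_j'$. All intersections are now orthogonal, so there is an adapted $J$ on $Z$ that is compatible with $\omega$ and makes $D$ holomorphic.

Choose orientation-preserving diffeomorphisms $e_j\to e_j'$ that are the identity near $G$ and send $e_j\cap\sigma_j$ to $e_j'\cap\sigma_j'$. Both spheres have square $-1$, so these maps lift to orientation-preserving isomorphisms of the symplectic normal bundles that are also the identity near $G$. The tubular neighborhood theorem gives a diffeomorphism $h$ from an open neighborhood $U$ of $D$ to a neighborhood of $D'$ that has this derivative along $e_j$, is the identity near $G$, and matches $\sigma_j$ with $\sigma_j'$. Along $e_j$, the structure $J$ preserves the tangent and the symplectic normal planes, so it is tamed by $h^*\omega'$. After shrinking $U$, the form $h^*\omega'$ tames $J$ on all of $U$, and $U$ and $h(U)$ avoid $M_\infty$ and $M'_\infty$. Shrinking $U$ once more, we extend $h_*J$ to an adapted structure $J'$ on $Z'$.

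\emph{Step 2: a fibered neighborhood of $D$.} The components of an $F$-curve disjoint from $D$ are orthogonal to $F^\perp$, by Lemma~\ref{lem:fiber}(iii), so they are multiples of $F$. Such a curve is therefore irreducible. By (R1) and (R2), $Z\setminus D$ is an $S^2$-bundle over a connected noncompact surface $\Sigma$. The same argument applies to $(Z',J')$.

The components of $D$ are independent and $H^3(Z;\Q)=0$, so
$$
H_1(\Sigma;\Q)=H_1(Z\setminus D;\Q)=H^3(Z,D;\Q)=0.
$$
Thus $\Sigma\cong\R^2$. Choose a closed disk in $\Sigma$ whose interior contains the image of the compact set $Z\setminus U$, and let $T\subset Z$ be the complement of the preimage of this interior. Then $T\subset U$ is a compact neighborhood of $D$ whose boundary is a circle of $F$-curves. The same holds for $h(T)\subset Z'$.

\emph{Step 3: putting the filling back.} Take $\epsilon$ so small that $N_\epsilon$ lies in the interior of $T$ and $h$ is the identity near $N_\epsilon$. Then
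$$
\widehat T=(T\setminus N_\epsilon)\cup W_\epsilon
$$
is a subset of $M$, and $h$ identifies it with a subset of $M'$. Extend $J|_{Z\setminus N_\epsilon}$ over $W_\epsilon$ by a generic tame structure, and use the same extension for $J'$. We get adapted structures on $M$ and $M'$ that agree on $\widehat T$.

In both manifolds, the $F$-curves outside the interior of $\widehat T$ are the smooth spheres of Step 2, and all other $F$-curves lie in $\widehat T$. Every component of a reducible $F$-curve enters $\Int W_\epsilon$. Otherwise it would be a curve of negative square in $Z\setminus G$ or $Z'\setminus G$ orthogonal to $F$, hence a component of $D$ or $D'$ that misses $G$, and there is no such component. So both structures are regular, by (R4). The two Lefschetz fibrations and their sections coincide on $\widehat T$, which is the preimage of a disk containing all the critical values. Hence $\F(M)=\F(M')$.
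\end{proof}

\subsection{Proof of Theorem~\ref{thm:torelli}}
Equivalent factorizations give isomorphic Lefschetz fibrations, so (a) implies (b). Condition (b) implies (c) and (d) by Moser's argument and by definition, respectively.

Assume (c). The image of $W_{\F'}$ in the completion of $W_\F$ is compact. Applying the Liouville flow, we get a symplectic embedding of a rescaled copy of $W_{\F'}$ into $W_\F$, and it is a homotopy equivalence. So $M_\F$ is a closure of this copy, as is a rescaled copy of $M_{\F'}$. Proposition~\ref{prop:closure} gives (a).

Assume (d), and let $\omega_t$ be a path on $W_\F$ ending at the form of $W_{\F'}$. By Gray's theorem, the induced contact structures on the boundary are carried to each other by an isotopy. We can therefore attach to $(W_\F,\omega_t)$ a piece of the symplectization, followed by the cap of $W_\F$ with its form multiplied by a fixed large constant. This gives a smooth family $M_t$ of symplectic manifolds with pointed rulings. Here $M_0$ is a rescaled copy of $M_\F$, and $M_1$ is a closure of $W_{\F'}$. Thus
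$$
\F(M_\F)=\F(M_0)=\F(M_1)=\F(M_{\F'}),
$$
where the last equality is Proposition~\ref{prop:closure}. This is (a). \qed

\begin{remark}\label{rmk:false}
The theorem does not hold for arbitrary planar open books. Take the standard open book of $L(4,1)$ and its stabilization that splits one hole in two, and form their boundary connected sum along the outer boundaries. Applying the lantern relation to one summand or to the other gives two factorizations. In both cases the filling is the boundary connected sum of the two fillings of $L(4,1)$. However, only one of the factorizations contains a curve with four boundary components on each side.
\end{remark}

\section{Polynomial arrangements and fiber products}\label{sec:blocks}

\subsection{Two triples of strands}
We label the six holes by $p_0,p_1,p_2,q_0,q_1,q_2$, with indices in $\Z/3$. Let $\zeta=e^{2\pi i/3}$ and $\mu_3=\{1,\zeta,\zeta^2\}$. The \emph{shape} of a triple $y=(y_0,y_1,y_2)$ of distinct complex numbers is
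$$
\operatorname{sh}(y)=\frac{\sum\zeta^{-i}y_i}{\sum\zeta^{i}y_i}\in\cpone\setminus\mu_3.
$$
It identifies triples up to affine maps with $\cpone\setminus\mu_3$, and it tends to $\zeta^i$ when $y_{i+1}$ and $y_{i+2}$ collide. Let $\Phi=\pi_1(\cpone\setminus\mu_3,0)$, a free group of rank two, and let $\rho$ be the automorphism of $\Phi$ induced by multiplication by $\zeta$. We take $p_i=\zeta^{2i}$, $q_i=\zeta^{2i}+10$ as the base point of the space $\Conf_6(\C)$ of ordered configurations. The shapes of the two triples define a surjection
$$
\theta: PB_6\to\Phi\times\Phi .
$$
The space $\Conf_6(\C)$ is the complement of nine divisors in $\Conf_3(\C)\times\Conf_3(\C)$, and $\Phi$ is the quotient of $PB_3$ by its center. So $\ker\theta$ is normally generated by twists of eleven types: those about curves enclosing exactly a pair $\{p_i,q_j\}$, exactly the three holes $p_i$, or exactly the three holes $q_j$. Twists of the same type are conjugate.

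\begin{lemma}\label{lem:pencils}
Consider six lines with distinct slopes, of which the first three are concurrent and so are the last three. Suppose that the other nine intersections are double points, and that the eleven singular points have distinct $x$-coordinates. Then the monodromy group of the arrangement is $\ker\theta$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the space of such arrangements with no singular point over $x=0$. An arrangement is determined by its six values at $x=0$ and its two triple points, so $\mathcal A$ is a Zariski open subset of $\Conf_6(\C)\times\C^4$. Hence $\mathcal A$ is connected, and evaluation at $x=0$ maps $\pi_1(\mathcal A)$ onto $PB_6$. Transport along a loop in $\mathcal A$ takes the monodromy group to itself and conjugates it by the image of the loop. So this group is normal. It is generated by one twist of each of the eleven types.
\end{proof}

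\subsection{The two blocks}

\begin{prop}\label{prop:blocks}
There are central blocks $\B$ and $\B'$ such that
$$
H(\B)=\theta^{-1}\{(x,x):x\in\Phi\},\qquad \theta(H(\B'))=\{(x,\rho(x)):x\in\Phi\},
$$
and such that, for every $r\geq1$, the sequence $\B^r(\B')^r$ is Hurwitz equivalent to the factorization of an arrangement of six polynomials that have the same degree, distinct leading coefficients, and transverse intersections.
\end{prop}

\begin{proof}
\emph{Step 1: two triples with simultaneous collisions.} For a small $\eta>0$, put
$$
u=x+\eta/x,\quad u_i=\zeta^i+\eta\zeta^{-i},\qquad v=x+\zeta\eta/x,\quad v_i=\zeta^i+\eta\zeta^{1-i},
$$
$$
P_i(x)=u_iu+u_{i+1}u_{i+2},\qquad Q_i(x)=v_iv+v_{i+1}v_{i+2}.
$$
We have $P_{i+1}-P_{i+2}=(u_{i+1}-u_{i+2})(u-u_i)$, which has simple zeros at $x=\zeta^i$ and $x=\eta\zeta^{-i}$. Similarly, $Q_{j+1}-Q_{j+2}$ has simple zeros at $x=\zeta^j$ and $x=\eta\zeta^{1-j}$. So both triples degenerate over the same six \emph{special points}. The pair of indices $(i,j)$ of the collision is $(i,i)$ at $x=\zeta^i$, and $(i,i+1)$ at $x=\eta\zeta^{-i}$.

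The circle $S=\{|x|=\sqrt\eta\}$ divides $\cpone$ into an outer and an inner disk, each containing three special points. On $S$, both $P_i$ and $Q_i$ are close to $\zeta^{2i}$. The shape of $P$ is the M\"obius function of $u$ that sends $u_i$ to $\zeta^i$, and likewise for $Q$. Therefore, as $\eta\to0$,
\begin{equation}\label{eq:limit}
(\operatorname{sh} P,\operatorname{sh} Q)\ \text{ approaches }\
\begin{cases}(x,x)&\text{on the outer disk},\\ (\eta/x,\ \zeta\eta/x)&\text{on the inner disk},\end{cases}
\end{equation}
uniformly in the spherical metric. We fix a sufficiently small $\eta$.

\emph{Step 2: pinning the triples together.} We look for six functions of the form
$$
p_i=aP_i,\qquad q_j=bQ_j+c,
$$
where $a,b,c$ are Laurent polynomials in $x$. At each special point, with indices $(i,j)$, we impose the linear condition
\begin{equation}\label{eq:pin}
aP_{i+1}=bQ_{j+1}+c,
\end{equation}
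so that the two colliding pairs meet at the same point. We also impose two open conditions.

\begin{enumerate}
\item[(A)] On $S$, the triple $(a,b,c)$ is close to $(1,1,10)$.
\item[(B)] On some small disk $\Delta\subset\{|x|>\sqrt\eta\}$ that contains no special points, the arrangement has the same singularities and monodromy group as an arrangement in Lemma~\ref{lem:pencils}.
\end{enumerate}

To arrange (B), fix a nonspecial point $x_0$ with $|x_0|>\sqrt\eta$. For generic affine functions $a_0,b_0,c_0$ of a variable $t$, the lines $a_0(t)P_i(x_0)$ and $b_0(t)Q_j(x_0)+c_0(t)$ are as in Lemma~\ref{lem:pencils}. We may assume that all their intersections lie over $|t|<1$. Let $\Delta=\{|x-x_0|\le r_0\}$ with $r_0$ small. Then (B) holds whenever $(a,b,c)$ is close on $\Delta$ to $(a_0,b_0,c_0)((x-x_0)/r_0)$. The two triple points persist under approximation, because they lie over the zeros of $a$ and $b$.

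By Runge's theorem, we can approximate these data on $S\cup\Delta$, and simultaneously a solution of \eqref{eq:pin} at the special points, by Laurent polynomials. A small correction to $c$ makes \eqref{eq:pin} exact. So (A) and (B) hold on a nonempty open subset of the vector space of solutions of \eqref{eq:pin} in which $a,b$ have exponents in $[-K+1,K-1]$ and $c$ has exponents in $[-K,K]$, provided $K$ is large.

Take a generic element of this open set. The functions $a$ and $b$ have simple zeros, away from the special points. The differences $p_i-q_j$ have simple zeros in $\C^*$ by Bertini's theorem, since $c$ is constrained only by its values at the special points. The polynomials $x^Kp_i$ and $x^Kq_j$ have degree $2K$, distinct leading coefficients, and distinct values at $0$. Their graphs meet transversely. This is our arrangement.

\emph{Step 3: monodromy.} Take the base point $x=\sqrt\eta$. Let $\B'$ and $\B$ be the parts of the factorization that come from the inside and the outside of $S$. By (A), the braid over $S$ is $K$ full twists, and the braid over a large circle is $2K$ full twists. So both $\B'$ and $\B$ are central blocks.

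The shapes of our two triples are $\operatorname{sh}P$ and $\operatorname{sh}Q$. Hence the twist at an intersection point has trivial image under $\theta$, except for the six points given by \eqref{eq:pin}. Each of these contributes a single Dehn twist, whose image is the monodromy of $(\operatorname{sh}P,\operatorname{sh}Q)$ around the corresponding special point. By \eqref{eq:limit}, $\theta(H(\B))$ is the diagonal and $\theta(H(\B'))$ is the graph of $\rho$. By (B) and Lemma~\ref{lem:pencils}, $H(\B)$ contains $\ker\theta$.

Finally, substitute $x^r+R$ for $x$, where $R$ is large. A disk that contains the projections of all the intersection points has $r$ disjoint preimages, and the monodromy outside this disk is central. So the factorization of the new arrangement is $(\B'\B)^r$. The blocks can be reordered by Lemma~\ref{lem:central}.
\end{proof}

\section{Distinguishing the fillings}\label{sec:distinguish}

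\subsection{A group associated to a factorization}
For a sequence $\F$ of curves in the six-holed disk, let $R(\F)$ be the normal closure in $\Phi$ of
$$
\{x\in\Phi:\ (1,x)\in\theta(H(\F))\}.
$$
This subgroup is unchanged by Hurwitz moves and by conjugation by pure braids. If the exponents $\alpha_0,\dots,\alpha_6$ are distinct, then a diffeomorphism of $P$ that commutes with $\phi$ preserves each boundary component, so it acts on curves as a pure braid. In this case Theorem~\ref{thm:torelli} shows that
\begin{equation}\label{eq:invariant}
R(\F)\ \text{ depends only on the symplectic deformation type of }W_\F.
\end{equation}

Let $\Pi=\Phi\rtimes\langle a\mid a^3\rangle$, where $axa^{-1}=\rho(x)$. This is the orbifold fundamental group of $(\cpone\setminus\mu_3)/\mu_3$, a disk with two cone points of order three, so
$$
\Pi=\langle a\mid a^3\rangle*\langle b\mid b^3\rangle.
$$
Its commutator subgroup $R_0$ is the normal subgroup of $\Phi$ generated by the elements $x^{-1}\rho(x)$. The quotient $\Phi/R_0$ is cyclic of order three.

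Fix $n\ge1$. Given $\gamma=(\gamma_0,\dots,\gamma_n)\in R_0^{n+1}$, let $g_l\in PB_6$ be a braid on the strands $q_0,q_1,q_2$ with $\theta(g_l)=(1,\gamma_l)$, chosen to be trivial if $\gamma_l=1$. Define
$$
\E(\gamma)=\B\cdot g_1\B\cdots g_n\B\cdot(g_0\B')^{n+1},\qquad \F(\gamma)=\E(\gamma)\cdot\E(\gamma)\cdot\mathcal T.
$$
Here $\mathcal T$ is a fixed collection of boundary-parallel curves, with at least one around each hole. We write $\F_0=\F(1,\dots,1)$.

By Proposition~\ref{prop:blocks} and Section~\ref{ss:algebraic}, $\F_0$ is equivalent to an algebraic factorization for some graph $G(\alpha)$. We choose $\mathcal T$ so that the $\alpha_i$ are distinct. Since the blocks are central, every $\F(\gamma)$ is a factorization of the same monodromy. Its curves enclose the same holes as those of $\F_0$.

\begin{lemma}\label{lem:collapse}
The group $R(\F(\gamma))$ is the normal subgroup of $\Phi$ generated by the elements
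$$
x^{-1}\gamma_0\,\rho(x)\,\gamma_0^{-1}\quad\text{and}\quad[\gamma_l,x],\qquad x\in\Phi,\quad 1\le l\le n.
$$
If $R(\F(\gamma))=R_0$, then $\F(\gamma)$ is Hurwitz equivalent to $\F_0$.
\end{lemma}

\begin{proof}
A subgroup of $\Phi\times\Phi$ that contains the diagonal has the form $\{(x,y):x^{-1}y\in R\}$ for a normal subgroup $R\subset\Phi$. If it is generated by the diagonal and some pairs $(x,y)$, then $R$ is the normal closure of the corresponding elements $x^{-1}y$. The groups $\theta(H(g_l\B))$ and $\theta(H(g_0\B'))$ consist of the pairs $(x,\gamma_lx\gamma_l^{-1})$ and $(x,\gamma_0\rho(x)\gamma_0^{-1})$, respectively. This gives the first claim.

Suppose that $R(\F(\gamma))=R_0$. The groups $H(\E(\gamma))$ and $H(\E(1,\dots,1))$ both contain $\ker\theta$, so both are equal to $\theta^{-1}\{(x,y):x^{-1}y\in R_0\}$. This group contains every $g_l$. By Lemma~\ref{lem:central}, we can use the first copy of $\E(\gamma)$ to remove the conjugations from the second copy, one block at a time. We then use the new second copy to remove them from the first.
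\end{proof}

\subsection{Encoding a word problem}
By the Novikov--Boone theorem, there is a finitely presented group
$$
U_0=\langle u_1,\dots,u_{d-1}\mid r_1,\dots,r_{n-1}\rangle
$$
with unsolvable word problem. We may assume that its generators are nontrivial. This fixes the number $n$. For an integer $p\geq2$, let
$$
U=U_0*\langle u_d\mid r_n\rangle,\qquad r_n=u_d^{\,p}.
$$
Put $L=100(d+1)$ and $I_j=\{L+100j,\dots,L+100j+99\}$ for $0\le j\le d$. These are disjoint sets of integers in $[L,2L)$. With products taken in increasing order, define
$$
A_j=\prod_{\nu\in I_j}(ab)^{3\nu}(ab^2)^3\quad(1\le j\le d),\qquad V(y)=\prod_{\nu\in I_0}y\,(ab)^\nu\,y^{-1}(ab)^{-\nu}.
$$
The exponent sums of $A_j$ are divisible by three, so $A_j\in R_0$. For a word $\beta$ in the letters $u_j$, let $\beta(A)\in R_0$ be the result of substituting $A_j$ for $u_j$. Given a word $\beta$ in $u_1,\dots,u_{d-1}$, set
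$$
\gamma_0=V(\beta(A)),\qquad \gamma_l=r_l(A)\quad(1\le l\le n),\qquad \F_{\beta,p}=\F(\gamma_0,\dots,\gamma_n).
$$
For a factorization $\F$, let $o(\F)\in\{1,2,\dots,\infty\}$ be the order of the element $A_d\in\Phi$ in the quotient of $\Phi/R(\F)$ by its center.

\begin{lemma}\label{lem:dichotomy}
\textup{(1)} If $\beta=1$ in $U_0$, then $R(\F_{\beta,p})=R_0$.

\textup{(2)} If $\beta\ne1$ in $U_0$, then $o(\F_{\beta,p})=p$.
\end{lemma}

\begin{proof}
Let $Q=\Phi/R(\F_{\beta,p})$. By Lemma~\ref{lem:collapse}, the elements $\gamma_1,\dots,\gamma_n$ are central in $Q$, and $\rho(x)=\gamma_0^{-1}x\gamma_0$ in $Q$ for all $x\in\Phi$.

(1) Let $Q_1$ be the quotient of $Q$ by the central subgroup $\langle\gamma_1,\dots,\gamma_n\rangle$. The kernel of $\Phi\to Q_1$ is invariant under $\rho$, so it is normal in $\Pi$. It contains $\beta(A)$, because $\beta$ is a consequence of the relators $r_l$. Hence it contains $\gamma_0$, which is a product of conjugates of $\beta(A)^{\pm1}$ in $\Pi$. So $\gamma_0$ is central in $Q$, and $\rho(x)=x$ in $Q$. This shows that $R_0\subset R(\F_{\beta,p})$. The opposite inclusion holds because $\Phi/R_0$ is abelian and $\rho$ acts trivially on it.

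(2) Consider the group
$$
\overline Q=\Pi/\langle\!\langle\gamma_0a,\gamma_1,\dots,\gamma_n\rangle\!\rangle
=\big(U*\langle a\mid a^3\rangle*\langle b\mid b^3\rangle\big)\big/\langle\!\langle u_1^{-1}A_1,\dots,u_d^{-1}A_d,\ V(\beta)a\rangle\!\rangle .
$$
The natural map $\Phi\to\overline Q$ is onto, since $a=\gamma_0^{-1}$ in $\overline Q$. By Lemma~\ref{lem:collapse}, it factors through $Q$.

We claim that the relators in the second description satisfy the small cancellation condition $C'(1/6)$ over the free product. Since $\beta\neq1$, it counts as a single letter. After cyclic reduction, each relator has length at least $400L$. It consists of $100$ or $200$ maximal runs of the periodic words $(ab)^\infty$ or $(ab)^{-\infty}$, each of length at most $12L$, separated by at most six letters.

The runs in the words $A_j$ are all positive and have pairwise distinct lengths, and those in $A_j^{-1}$ are all negative. The runs in $V(\beta)$ have exponents $\nu,-\nu,\nu+1,-(\nu+1),\dots$, while those in its inverse have exponents $\nu,-\nu,\nu-1,-(\nu-1),\dots$. Thus three consecutive complete runs determine the cyclic relator, its orientation, and the position within it. A piece cannot contain three such runs, so its length is at most $60L<400L/6$. This proves the claim.

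By \cite[Chapter V, Theorem 9.3 and Corollary 9.4]{LS}, the factor $U$ embeds in $\overline Q$. If $A_d^e$ is central in $Q$, then it is central in $\overline Q$, so $u_d^e$ is central in the free product $U$. This forces $p\mid e$. Conversely, $A_d^{\,p}=\gamma_n$ is central in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The factorization $\F_0$ and the graph $G(\alpha)$ depend only on $n$, and not on $p$ or $\beta$. By Theorem~\ref{thm:djvs}, $W_{\F_0}$ is Stein deformation equivalent to a Milnor fiber $W$ of a singularity with this graph. The singularity has reduced fundamental cycle, so it is sandwiched, and its multiplicity is $7$.

By Lemma~\ref{lem:finite}, the invariant $o(\F)$ takes finitely many values on algebraic factorizations. Choose an integer $p\geq2$ different from all of them. Let $\beta_1,\beta_2,\dots$ be an effective enumeration of the words in the generators of $U_0$, and put
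$$
W_j=W_{\F_{\beta_j,p}}.
$$
The blocks $\B,\B'$, the collection $\mathcal T$, and the number $p$ are fixed finite data. So the factorization of $W_j$, and with it a braided wiring diagram, can be computed from $j$.

Lemma~\ref{lem:homeo} shows that $W$ is simply connected and that (1) holds. If $\beta_j=1$ in $U_0$, then by Lemmas~\ref{lem:dichotomy} and~\ref{lem:collapse} the factorization of $W_j$ is Hurwitz equivalent to $\F_0$. So $W_j$ is Stein deformation equivalent to $W$. If $\beta_j\neq1$, then $o(\F_{\beta_j,p})=p$. By \eqref{eq:invariant}, Theorem~\ref{thm:djvs} and the choice of $p$, the filling $W_j$ is not symplectically deformation equivalent to any Milnor fiber of a singularity with graph $G(\alpha)$. These are all the singularities with link $Y$, since the oriented link determines the resolution graph \cite{Ne}. This proves (2). An algorithm as in (3) would solve the word problem in $U_0$.

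For the last statement, fix $\beta\ne1$ and let $p$ vary. The fillings $W_{\F_{\beta,p}}$ satisfy (1), and they are distinguished by the invariant $o(\F_{\beta,p})=p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:markov}]
By Theorem~\ref{thm:torelli}, the three equivalence relations coincide for the pair $W_j$, $W_{\F_0}$. By the preceding proof, they hold exactly when $\beta_j=1$ in $U_0$.
\end{proof}

\begin{remark}
The same proof applies directly to arrangements. There is no algorithm that decides whether a braided wiring diagram on six strands, without tangencies and compatible with the fixed decorated germ above, is realized up to isotopy by a picture deformation. All the diagrams involved have the same incidence matrix, and this matrix is realized by a picture deformation.
\end{remark}

\begin{remark}\label{rmk:smooth}
In \cite{PS2}, a filling is called unexpected if it is not diffeomorphic to a Milnor fiber. Our invariant $R(\F)$ is symplectic, and we have not determined the smooth types of the fillings $W_j$. Either answer would be of interest. If some $W_j$ with $\beta_j\neq1$ is diffeomorphic to $W$ relative to the boundary, then one smooth $4$-manifold carries two inequivalent Stein structures that induce the same contact structure on its boundary. If there is no such $j$, then diffeomorphism relative to the boundary is undecidable for compact simply connected $4$-manifolds.
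\end{remark}

\end{document}
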